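\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{de}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Proof}{\noindent{\bf Proof. }}
\newcommand{\cqfd}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\Om}{\Omega}
\newcommand{\g}{\nabla}
\newcommand{\dr}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\title{Global uniqueness in three-dimensional elasticity imaging for a bounded measurable Lam\'e parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that static measurements on the boundary of a three-dimensional isotropic elastic body determine both Lam\'e moduli when $\lambda$ is only bounded and measurable and $\mu$ is of class $C^{1,1}$. No smallness condition is imposed, and nothing is assumed about the discontinuities of $\lambda$. The proof rests on a change of function that avoids differentiating $\lambda$, and on a holomorphic dependence theorem for transport systems with bounded coefficients.
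\end{abstract}

\noindent{\footnotesize Mathematics Subject Classification: 35R30, 74B05, 74G75.}

\section{Introduction}

In \cite{ANS}, Ammari, Nguyen and Seppecher recover a discontinuous optical absorption from acousto-optic data. A weak Helmholtz decomposition gives them an elliptic equation whose solution is too rough for energy methods. They then pass to a new unknown that absorbs the discontinuities and belongs to $H^1$. We carry this idea to a problem with boundary data only: the Calder\'on problem of isotropic elasticity.

This problem asks whether displacements and tractions on the surface of a body determine its Lam\'e moduli $\lambda$ and $\mu$. Ikehata \cite{Ik} solved its linearization at constant moduli. In dimension three, Nakamura and Uhlmann \cite{NU} and Eskin and Ralston \cite{ER} proved uniqueness for smooth moduli with $\g\mu$ small. The planar case is treated in \cite{IY}. Discontinuous moduli have been identified under structural assumptions, for instance when they are constant on the cells of a known partition \cite{BFMRV}.

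To our recollection, uniqueness for smooth moduli without smallness was announced in the preprint \cite{OA2}, which we have not been able to consult. As we remember it, that work transfers exponential solutions between the two media and compares two transport systems of rank three over the conic of null directions. Our proof follows this scheme, which has roots in \cite{Es,Ce}. We claim no priority for the scheme or for the smooth case, and we use no result of \cite{OA2}.

Our aim is to allow arbitrary discontinuities of $\lambda$. This coefficient belongs to the principal part of the system, and for the scalar conductivity equation in dimension three bounded measurable coefficients are not determined by boundary data \cite{OA1}. To our knowledge, the question for elasticity has remained open even when $\mu$ is smooth with a small, nonzero gradient.

Let $\Om\subset\R^3$ be a bounded domain of class $C^1$. We call a real pair $(\lambda,\mu)$ \emph{admissible} if $\lambda\in L^\infty(\Om)$, $\mu$ is the restriction of a function in $W^{2,\infty}(\R^3)$, and
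\[
\mu\ge c,\qquad 3\lambda+2\mu\ge c\qquad\text{in }\Om
\]
for some $c>0$. Write $\e(u)=\frac12(\g u+\g u^T)$ and
\[
Lu=\g(\lambda\dv u)+2\dv(\mu\e(u)),\qquad
\cE(u,v)=\int_\Om\lambda\dv u\dv v+2\mu\,\e(u):\e(v).
\]
By Korn's inequality, each $f\in H^{1/2}(\dr\Om)^3$ is the trace of a unique $u\in H^1(\Om)^3$ with $Lu=0$. The measurements form the displacement-to-traction map $\Lambda$, defined by $\langle\Lambda f,v|_{\dr\Om}\rangle=\cE(u,v)$.

\begin{theo}\label{main}
Let $(\lambda_1,\mu_1)$ and $(\lambda_2,\mu_2)$ be admissible. If $\Lambda_1=\Lambda_2$, then $\mu_1=\mu_2$ and $\lambda_1=\lambda_2$ almost everywhere in $\Om$.
\end{theo}

The first part of the proof converts the measurements into internal data. In the manner of \cite{ANS}, we replace the discontinuous dilatation $\dv u$ by $p=(\lambda+2\mu)\dv u$. This function lies in $H^1_{\rm loc}$ and solves an equation in which $\lambda$ does not appear. A weighted Helmholtz decomposition then produces exponential solutions. Such substitutions are known in unique continuation \cite{LNUW}, and the decomposition is a variant of the one in \cite{ER}. The outcome is a matrix field $G$, depending on a complex direction, which compares the two media.

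The second part shows that $G$ is holomorphic in the direction. For smooth moduli one differentiates its equation. Here that operation creates a space derivative of $G$ which we cannot control. Proposition \ref{holo}, the main new tool, overcomes this by working in fractional Sobolev spaces of the direction variable. Liouville's theorem then identifies the moduli.

Throughout, dot products of complex vectors are bilinear, and we set
\[
\gamma=\frac1\mu,\qquad \ell=\log\mu,\qquad \nu=\frac{\lambda+\mu}{\lambda+2\mu},\qquad S=\g^2\gamma-(\Delta\gamma)I .
\]
The matrix $S$ is bounded and $\dv S=0$. The functions $\nu$ and $1-\nu$ have positive lower bounds.

\section{Preliminaries}

\subsection{The shear modulus at the boundary}

We use singular solutions, as in \cite{Al}, chosen so that they do not see $\lambda$.

\begin{prop}
If $\Lambda_1=\Lambda_2$, then $\mu_1-\mu_2$ and its gradient vanish on $\dr\Om$.
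\end{prop}

\Proof For $y\notin\overline\Om$, let $v=\g|x-y|^{-1}$. Then $\dv v=0$, $\Delta v=0$, $\e(v)=\g v$ and $|\g v|^2=6|x-y|^{-6}$. For either medium, let $u$ be the solution with the same trace as $v$ and put $\phi=v-u\in H^1_0$. Then
\[
\langle\Lambda v,v\rangle=2\int_\Om\mu|\g v|^2-\cE(\phi,\phi),\qquad
\cE(\phi,\phi)=\cE(v,\phi)=-2\int_\Om(\g v\,\g\mu)\cdot\phi .
\]
With $\delta=\operatorname{dist}(\cdot,\dr\Om)$, the inequalities of Hardy and Korn give $\cE(\phi,\phi)\le C\|\delta\g v\|_{L^2}^2$. Hence $m=\mu_1-\mu_2$ satisfies
\[
\Big|\int_\Om m\,|x-y|^{-6}dx\Big|\le C\int_\Om\delta^2|x-y|^{-6}dx .
\]
Suppose that $m\ge c\delta$, or $-m\ge c\delta$, on $\Om\cap U$, where $U$ is a neighborhood of $x_0\in\dr\Om$ and $c>0$. Shrink $U$ so that $C\delta\le c/2$ there. Then $\int_{\Om\cap U}\delta|x-y|^{-6}dx$ stays bounded as $y\to x_0$, which contradicts Fatou's lemma.

This sign condition holds if $m(x_0)\ne0$, so $m=0$ on $\dr\Om$. It then holds again if $\g m(x_0)\neq0$. \cqfd

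From now on we assume $\Lambda_1=\Lambda_2$. We extend $\mu_1$ to a function of $W^{2,\infty}(\R^3)$ with a positive lower bound, and set $\mu_2=\mu_1$ and $\lambda_1=\lambda_2=0$ outside $\Om$. By the proposition, $\mu_2\in W^{2,\infty}(\R^3)$. We fix a ball $B\Supset\Om$ and write $2B$, $3B$ for its concentric dilates.

\subsection{Second order systems}

A nonzero $\theta\in\C^3$ is \emph{null} if $\theta\cdot\theta=0$. It is \emph{normalized} if its real and imaginary parts are orthonormal. We write $D=\theta\cdot\g$. For $\tau\ge1$, let $\|v\|_{\pm1}=\|(1-\tau^{-2}\Delta)^{\pm1/2}v\|_{L^2(\R^3)}$, and let $\|v\|_{1,U}=\|v\|_{L^2(U)}+\tau^{-1}\|\g v\|_{L^2(U)}$. We consider systems
\begin{equation}\label{form}
\cP v=\Delta v+\sum_jA_j\dr_jv+\sum_j\dr_j(C_jv)+C_0v
\end{equation}
with bounded measurable matrix coefficients, and put $\cP_\tau=e^{-\tau\theta\cdot x}\cP e^{\tau\theta\cdot x}$.

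\begin{lem}\label{carl}
Let $\theta$ be normalized, $U$ a ball, and $\tau$ large.
\begin{itemize}
\item[(i)] If $v\in H^1$ has compact support in $U$, then $\|v\|_1\le C\tau^{-1}\|\cP_\tau v\|_{-1}$.
\item[(ii)] For $F\in H^{-1}(\R^3)$ there is $v$ with $\cP_\tau v=F$ in $U$ and $\|v\|_1\le C\tau^{-1}\|F\|_{-1}$.
\item[(iii)] If $v\in H^1_{\rm loc}(2U)$ and $\cP_\tau v=0$, then $\|v\|_{1,U}\le C\|v\|_{L^2(2U)}$.
\end{itemize}
\end{lem}

\Proof Let $\varphi=-\operatorname{Re}\theta\cdot x$ and $\varphi_\eta=\varphi+\varphi^2/(2\eta\tau)$. We use the Carleman estimate of Salo and Tzou, in the form of \cite[Section 2]{KU}: for $\tau^{-1}\ll\eta\ll1$ and $v\in C_c^\infty(U)$,
\[
\tau\eta^{-1/2}\|v\|_1\le C\|e^{\tau\varphi_\eta}\Delta e^{-\tau\varphi_\eta}v\|_{-1}.
\]
Since $|\g\varphi_\eta|\le2$ on $U$, the lower order terms of \eqref{form} contribute at most $C\tau\|v\|_1$. They are absorbed by fixing $\eta$ small. The factors $e^{\pm\varphi^2/2\eta}$ and $e^{\pm i\tau\operatorname{Im}\theta\cdot x}$ act boundedly in both norms on functions supported in $U$, uniformly in $\tau$. This proves (i).

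The transpose of $\cP$ again has the form \eqref{form}, so (ii) follows from (i) for $-\theta$ and the Hahn--Banach theorem. Part (iii) is Caccioppoli's inequality. \cqfd

\subsection{Transport systems}

For normalized $\theta$, let $e=\operatorname{Re}\theta\times\operatorname{Im}\theta$ and $\Pi_t=\{x\cdot e=t\}$. On each plane $\Pi_t$, the operator $D$ is twice the Cauchy--Riemann operator.

\begin{lem}\label{transp}
Let $M$ be a bounded measurable matrix field and $U$ a ball.
\begin{itemize}
\item[(i)] If $v,Dv\in L^2$ and $v$ has compact support in $U$, then $\|v\|_{L^2}\le C\|Dv-Mv\|_{L^2}$. The same holds on each plane $\Pi_t$. The constant depends only on $U$ and $\|M\|_{L^\infty}$.
\item[(ii)] For $F\in L^2(U)$, the equation $Dv-Mv=F$ has a solution in $L^2(U)$.
\item[(iii)] There is a countable measurable partition $\R=\bigcup J_n$ such that $DY=MY$ has, on each set $U\cap\{x\cdot e\in J_n\}$, a measurable matrix solution with $Y$ and $Y^{-1}$ bounded.
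\end{itemize}
\end{lem}

\Proof The operator $T=D-\kappa\theta\cdot x=e^{\kappa|x|^2/2}De^{-\kappa|x|^2/2}$ satisfies $[T^*,T]=4\kappa$. Thus $\|Tv\|^2\ge4\kappa\|v\|^2$, in space and on each plane. Taking $\kappa$ large gives (i), and (ii) follows by duality.

For (iii), let $\mathbb D$ be a large disc and $N\in L^4(\mathbb D)$, extended by zero. The Cauchy transform and the contraction principle give local invertible $W^{1,4}$ solutions of $DY=NY$. Their transition matrices are holomorphic. Holomorphic vector bundles on $\C$ are trivial \cite[Theorem 30.4]{Fo}, so there is an invertible solution $Y_N\in W^{1,4}(\mathbb D)$.

For $N'$ close to $N$ in $L^4$, the contraction principle gives a solution $Y_N(I+Z)$ with $\|Z\|_{L^\infty}\le\frac12$, depending continuously on $N'$. Countably many such neighborhoods cover $L^4(\mathbb D)$. Their preimages under the measurable map $t\mapsto M|_{\Pi_t}$ yield the partition. \cqfd

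\section{Recovering the internal data}

We proceed in five steps. The first two rewrite the Lam\'e system without derivatives of $\lambda$. The third constructs exponential solutions, and the fourth transfers them from one medium to the other. The last one assembles the matrix $G$. In this section $\theta$ is normalized, unless stated otherwise.

\subsection{Step 1: The change of function argument}

Expanding $L$, we find
\begin{equation}\label{expand}
Lu=\mu\Delta u+\g\big((\lambda+\mu)\dv u\big)+2\e(u)\g\mu-(\dv u)\g\mu .
\end{equation}
For $f\in H^2_{\rm loc}$ and $v=\gamma^2\g f$, the product rule gives $\mu\e(v)=\g^2(\gamma f)-f\g^2\gamma$. Therefore
\begin{equation}\label{key}
\mu\big(\e(v)-(\dv v)I\big)=(\g^2-I\Delta)(\gamma f)-fS ,
\end{equation}
and the first term on the right is divergence free.

\begin{prop}\label{change}
Let $u\in H^1_{\rm loc}$ solve $Lu=0$ in an open set, and let $p=(\lambda+2\mu)\dv u$. Then $p\in H^1_{\rm loc}$ and
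\begin{equation}\label{aug}
\left\{\begin{aligned}
&\mu\Delta u+\g(\nu p)+2\e(u)\g\mu-(\dv u)\g\mu=0,\\
&\dv(\gamma^2\g p)=2\e(u):S .
\end{aligned}\right.
\end{equation}
\end{prop}

\Proof The first equation is \eqref{expand}. For the second, test $Lu=0$ with $v=\gamma^2\g f$, where $f\in C_c^\infty$. By \eqref{key},
\[
0=\int p\dv v+2\e(u):\mu\big(\e(v)-(\dv v)I\big)=\int p\dv(\gamma^2\g f)-2f\,\e(u):S .
\]
Thus $\Delta(\gamma^2p)=\dv(p\g\gamma^2)+2\e(u):S\in H^{-1}_{\rm loc}$, and $p\in H^1_{\rm loc}$. \cqfd

After division by $\mu$ and $\gamma^2$, the system \eqref{aug} for $(u,p)$ has the form \eqref{form}.

\subsection{Step 2: A weighted Helmholtz decomposition}

Define
\begin{align*}
R_1(w,f)&=\mu\Delta w+2\e(w)\g\mu-(\dv w)\g\mu-2S\g f,\\
R_2(w,f)&=\dv(\gamma^2\g f)+\nu\dv w .
\end{align*}
After the same divisions, $(R_1,R_2)$ also has the form \eqref{form}.

\begin{prop}\label{helm}
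Let $w,f\in H^1_{\rm loc}$ with $R_2(w,f)\in L^2_{\rm loc}$. Then $u=w+\gamma^2\g f\in H^1_{\rm loc}$ and
\[
Lu=R_1+\g\big((\lambda+2\mu)R_2\big),\qquad (\lambda+2\mu)\dv u=\mu\dv w+(\lambda+2\mu)R_2 .
\]
\end{prop}

\Proof We have $\Delta f\in L^2_{\rm loc}$, so $f\in H^2_{\rm loc}$. The divergence of \eqref{key} gives
\[
L(\gamma^2\g f)=\g\big((\lambda+2\mu)\dv(\gamma^2\g f)\big)-2S\g f .
\]
Adding \eqref{expand} for $w$ gives the first identity. The second follows from $\dv u=(1-\nu)\dv w+R_2$. \cqfd

\subsection{Step 3: Amplitudes of exponential solutions}

\begin{de}
Let $u_\tau$ solve $Lu_\tau=0$ in $B$, for a sequence $\tau\to\infty$, and let $V_\tau=e^{-\tau\theta\cdot x}(u_\tau,p_\tau)$. Suppose that $\|V_\tau\|_{1,B}$ is bounded and that $V_\tau\rightharpoonup(a,P)$ in $L^2(B)$. We call $(b,q)=(\mu^{1/2}a,\gamma P)$ an \emph{amplitude} of the medium.
\end{de}

Let $\theta^\perp=\{b\in\C^3:\theta\cdot b=0\}=\C e\oplus\C\theta$. On the space $E_\theta=\theta^\perp\times\C$, define
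\begin{equation}\label{defA}
A(b,q)=\Big(-\tfrac12\big(\nu\mu^{1/2}q+b\cdot\g\ell\big)\theta,\ \ \mu^{1/2}\,\theta\cdot(\g^2\gamma)b\Big).
\end{equation}

\begin{lem}\label{limit}
Every amplitude $Y=(b,q)$ takes its values in $E_\theta$ and solves $DY=AY$.
\end{lem}

\Proof Write $V_\tau=(a_\tau,P_\tau)$. The fields $\tau^{-1}\g V_\tau$ are bounded in $L^2$ and tend to zero as distributions, so they tend to zero weakly in $L^2$. The relation $\tau\theta\cdot a_\tau+\dv a_\tau=P_\tau/(\lambda+2\mu)$ gives $\theta\cdot a=0$. Dividing \eqref{aug} by $\tau e^{\tau\theta\cdot x}$ and passing to the limit, we obtain
\[
2\mu Da+(D\mu)a+(\nu P+a\cdot\g\mu)\theta=0,\qquad 2\gamma^2DP+(D\gamma^2)P=2\theta\cdot Sa .
\]
Since $\theta\cdot Sa=\theta\cdot(\g^2\gamma)a$, these are the stated equations. \cqfd

\begin{prop}\label{exist}
{\rm (i)} If $Y=(\sigma\theta,q)\in L^2(3B)$ solves $DY=AY$, then $Y|_B$ is an amplitude.

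{\rm (ii)} There is an amplitude of the form $(e+\sigma\theta,q)$.
\end{prop}

\Proof By Proposition \ref{change} and Lemma \ref{carl}(iii), it suffices to construct solutions in $2B$ for which $V_\tau$ is bounded in $L^2(2B)$ and has the required weak limit.

(i) In $(R_1,R_2)(e^{\tau\theta\cdot x}(r,g))$, the terms of order $\tau$ vanish when
\begin{equation}\label{pot}
\mathcal Tr=2gS\theta,\qquad 2\gamma D(\gamma g)+\nu\,\theta\cdot r=0,
\end{equation}
where $\mathcal Tr=2\mu Dr+(D\mu)r+(r\cdot\g\mu)\theta-(\theta\cdot r)\g\mu$. Note that $\theta\cdot\mathcal Tr=2\mu D(\theta\cdot r)$.

Set $g=\mu^{3/2}\sigma$ and $r_0=q\bar\theta/2$, so that $\theta\cdot r_0=q$. The equation for $q$ in $DY=AY$ says that $2gS\theta-\mathcal Tr_0$ has values in $\theta^\perp$. The operator $\mathcal T$ preserves such fields. Lemma \ref{transp}(ii) therefore gives $r_1\in L^2(3B;\theta^\perp)$ such that $r=r_0+r_1$ solves the first equation of \eqref{pot}. The second one is the equation for $\sigma$.

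Let $(r_\tau,g_\tau)$ be the mollification of $(r,g)$ at scale $\tau^{-1/4}$. Mollification commutes with $D$, so the errors in \eqref{pot} tend to zero in $L^2(2B)$. The derivatives of $(r_\tau,g_\tau)$ of order at most two are $O(\tau^{1/2})$. The conjugated residual is thus $o(\tau)$ in $L^2(2B)$. By Lemma \ref{carl}(ii), the system $R_1=R_2=0$ has in $2B$ a solution
\[
(w,f)=\tau^{-1}e^{\tau\theta\cdot x}\big((r_\tau,g_\tau)+\rho_\tau\big),\qquad\|\rho_\tau\|_1\to0 .
\]
By Proposition \ref{helm}, $u=w+\gamma^2\g f$ solves $Lu=0$, and $p=\mu\dv w$. Hence $V_\tau\to(\gamma^2g\theta,\mu q)$ in $L^2(2B)$, which is the claim.

(ii) We start from a divergence free field, on which $L$ does not involve $\lambda$. Let $c=i\bar\theta/2$, so that $\theta\times c=e$, and set
\[
u_0=\tau^{-1}\operatorname{curl}\big(e^{\tau\theta\cdot x}\mu^{-1/2}c\big)=e^{\tau\theta\cdot x}(a_0+\tau^{-1}a_1),
\]
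where $a_0=\mu^{-1/2}e\in W^{2,\infty}$ and $a_1=\g\mu^{-1/2}\times c\in W^{1,\infty}$. We have $2\mu Da_0+(D\mu)a_0=0$. The only term of order $\tau$ in $Lu_0=\mu\Delta u_0+2\e(u_0)\g\mu$ is therefore $\tau\phi\,\theta e^{\tau\theta\cdot x}$, with $\phi=a_0\cdot\g\mu\in W^{1,\infty}$. Consequently
\[
Lu_0=\g(\phi e^{\tau\theta\cdot x})+e^{\tau\theta\cdot x}F_\tau,\qquad F_\tau=F^0_\tau+\tau^{-1}\dv F^1,
\]
with $F^0_\tau$ and $F^1=\mu\g a_1$ bounded in $L^\infty$. By Lemma \ref{carl}(ii), we can solve
\[
R_1(w,f)=-e^{\tau\theta\cdot x}F_\tau,\qquad R_2(w,f)=-\frac{\phi\, e^{\tau\theta\cdot x}}{\lambda+2\mu}\qquad\text{in }2B,
\]
with $(w,f)=e^{\tau\theta\cdot x}(\tilde w,\tilde f)$ and $\|(\tilde w,\tilde f)\|_1\le C/\tau$.

Then $u=u_0+w+\gamma^2\g f$ solves $Lu=0$, and $p=\mu\dv w-\phi e^{\tau\theta\cdot x}$. So $V_\tau$ is bounded in $L^2(2B)$. Moreover $\tilde w\to0$ and $\g\tilde f\rightharpoonup0$. Along a subsequence $V_\tau$ and $\tau\tilde f$ converge weakly, and $a=a_0+\gamma^2\theta\lim\tau\tilde f$. \cqfd

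\subsection{Step 4: Transfer to the second medium}

\begin{prop}\label{transfer}
For each amplitude $Y_1$ of the first medium, there is an amplitude $Y_2$ of the second such that $Y_2=Y_1$ in $B\setminus\overline\Om$.
\end{prop}

\Proof Let $u_{1,\tau}$ generate $Y_1$. Define $u_{2,\tau}=u_{1,\tau}$ outside $\Om$, and inside $\Om$ take the solution of $L_2u=0$ with the same trace. Since $\Lambda_1=\Lambda_2$, we have $L_2u_{2,\tau}=0$ in $B$.

Let $\cP_j$ be the system \eqref{aug} for medium $j$, written in the form \eqref{form}. By Proposition \ref{change}, $W=V_{2,\tau}-V_{1,\tau}$ belongs to $H^1$. It is supported in $\overline\Om$, and
\[
\cP_{2,\tau}W=(\cP_{1,\tau}-\cP_{2,\tau})V_{1,\tau}.
\]
The difference $\cP_1-\cP_2$ consists of lower order terms with coefficients supported in $\overline\Om$. The right side thus has norm $\|\cdot\|_{-1}$ at most $C\tau\|V_{1,\tau}\|_{1,B}$. Lemma \ref{carl}(i) bounds $\|W\|_1$, and we take a weak limit along a subsequence. \cqfd

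\subsection{Step 5: The comparison matrix}

Both $D$ and $A$ are linear in $\theta$, so the next statement is unchanged when $\theta$ is rescaled. We give $E_\theta$ the Hermitian norm of $\C^4$.

\begin{theo}\label{G}
For every null $\theta$ there is a field $G$ of endomorphisms of $E_\theta$, equal to $I$ outside $\overline\Om$, such that
\begin{equation}\label{eqG}
DG=A_2G-GA_1\quad\text{in }\R^3,\qquad\|G-I\|_{L^2}\le C,
\end{equation}
with $C$ independent of $\theta$. Moreover, the $\theta^\perp$ component of $G(b,q)$ lies in $b+\C\theta$.
\end{theo}

\Proof Normalize $\theta$. The subspace $\C\theta\times\C$ is invariant under $A_1$. Apply Lemma \ref{transp}(iii) in $3B$ to this subsystem. For each $n$ we obtain two solutions, which we extend by zero to the planes with $t\notin J_n$. By Proposition \ref{exist}(i) they are amplitudes. Together with the amplitude of Proposition \ref{exist}(ii), they form a matrix $\mathbf Y_1$ which is invertible on the planes with $t\in J_n$.

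Transfer the three columns by Proposition \ref{transfer} to get $\mathbf Y_2$, and set $G=\mathbf Y_2\mathbf Y_1^{-1}$ on these planes. As $n$ varies, this defines a measurable $G$ on $B$, equal to $I$ outside $\overline\Om$. We extend it by $I$.

On almost every plane, $D\mathbf Y_j=A_j\mathbf Y_j$ by Lemma \ref{limit}. Elliptic regularity gives $\mathbf Y_j\in W^{1,4}_{\rm loc}$ there, and $\mathbf Y_1^{-1}$ is locally bounded. So the product rule applies, and $\Gamma=G-I$ solves
\begin{equation}\label{eqGamma}
D\Gamma-A_2\Gamma+\Gamma A_1=A_2-A_1 .
\end{equation}
Lemma \ref{transp}(i) bounds $\Gamma$ in $L^2(\Pi_t)$, uniformly in $t$ and $\theta$. This proves \eqref{eqG}.

Finally, by \eqref{defA}, the coefficient of $e$ in any amplitude is annihilated by $D$. Corresponding columns of $\mathbf Y_1$ and $\mathbf Y_2$ agree outside $\overline\Om$, so their coefficients of $e$ agree everywhere. This is the last assertion. \cqfd

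\section{Identification of the Lam\'e moduli}

\subsection{Dependence on the direction}

For $z\in\C$, let
\[
\theta(z)=\tfrac12\big(1-z^2,\ i(1+z^2),\ 2z\big),\qquad\theta'(z)=(-z,iz,1),\qquad D_z=\theta(z)\cdot\g .
\]
This parametrizes all null directions except that of $(1,-i,0)$. We have $|\theta(z)|=(1+|z|^2)/\sqrt2$, and $\theta'(z),\theta(z)$ form a basis of $\theta(z)^\perp$.

The following result is proved in Appendix \ref{appB}.

\begin{prop}\label{holo}
Let $M(x,z)$ and $F(x,z)$ be matrix and vector valued polynomials in $z$ with coefficients in $L^\infty(\R^3)$. Suppose that for every $z\in\C$ there is $\Gamma(\cdot,z)\in L^2$, supported in $\overline\Om$, such that
\[
D_z\Gamma-M\Gamma=F\quad\text{in }\R^3.
\]
Then $z\mapsto\Gamma(\cdot,z)$ is an entire function with values in $L^2$.
\end{prop}

\begin{prop}\label{liou}
For every $\theta=\theta(z)$, the $\theta^\perp$ component of $G(b,q)$ equals $b$.
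\end{prop}

\Proof Use the coordinates $(\alpha,\sigma,q)$ on $E_\theta$, where $b=\alpha\theta'+\sigma\theta$. In these coordinates $A_1$ and $A_2$ are polynomials in $z$. Proposition \ref{holo}, applied to \eqref{eqGamma}, shows that the entries of $G$ are entire.

By Theorem \ref{G}, the component in question is $b+N_z(b,q)\theta$, where $N_z$ is linear in $(b,q)$ and
\[
\|N_z(b,q)\|_{L^2}\le C\,\frac{|b|+|q|}{1+|z|^2}.
\]
The entire functions $N_z(0,1)$ and $N_z(\theta',0)$ tend to zero at infinity, so they vanish. Next,
\[
\theta'-\frac2z\theta=\Big(-\frac1z,-\frac iz,-1\Big)
\]
is bounded for large $z$. Hence $-\frac2zN_z(\theta,0)=N_z(\theta'-\frac2z\theta,0)=O(|z|^{-2})$. So the entire function $N_z(\theta,0)$ vanishes as well. \cqfd

\subsection{Proof of Theorem \ref{main}}

Fix $\theta=\theta(z)$ and put $d=\ell_1-\ell_2$. By Proposition \ref{liou}, $G(b,q)=(b,\ m(b)+hq)$ for a scalar field $h$ and a field of linear forms $m$ on $\theta^\perp$. The first component of \eqref{eqG} contains no derivative of $G$. It reads
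\[
\nu_2\mu_2^{1/2}\big(m(b)+hq\big)+b\cdot\g\ell_2=\nu_1\mu_1^{1/2}q+b\cdot\g\ell_1 .
\]
Thus $m(b)=m\cdot b$, where
\begin{equation}\label{hm}
h=\frac{\nu_1\mu_1^{1/2}}{\nu_2\mu_2^{1/2}},\qquad m=\frac{\g d}{\nu_2\mu_2^{1/2}}
\end{equation}
do not depend on $\theta$. The second component of \eqref{eqG} gives, for all $b\in\theta^\perp$,
\begin{align}
Dh&=\tfrac12\nu_1\mu_1^{1/2}\,\theta\cdot m,\label{eqh}\\
b\cdot Dm&=\theta\cdot\big(\mu_2^{1/2}\g^2\gamma_2-h\mu_1^{1/2}\g^2\gamma_1\big)b+\tfrac12(\theta\cdot m)(b\cdot\g\ell_1).\label{eqm}
\end{align}
The vectors $\theta(z)$ span $\C^3$, so \eqref{hm} and \eqref{eqh} yield $\g h=\frac12h\g d$. Outside $\overline\Om$ we have $h=1$ and $d=0$. Therefore $h=(\mu_1/\mu_2)^{1/2}$, and \eqref{hm} shows that
\[
\nu_1=\nu_2=:\nu\quad\text{almost everywhere.}
\]

Multiply \eqref{eqm} by the Lipschitz function $\mu_2^{1/2}$, and use $\mu\g^2\gamma=-\g^2\ell+\g\ell\otimes\g\ell$. With $n=\mu_2^{1/2}m=\g d/\nu$, we get
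\[
b\cdot D(n-\g d)=\theta\cdot(\g\ell_2\otimes\g\ell_2-\g\ell_1\otimes\g\ell_1)b+\tfrac12(\theta\cdot n)(b\cdot\g\ell_1)+\tfrac12(D\ell_2)(b\cdot n).
\]
The field $X=n-\g d=(\nu^{-1}-1)\g d$ is real, bounded and compactly supported, and $|\g d|\le C|X|$. Hence $b\cdot DX$ is a bounded function and
\[
|b\cdot DX|\le C|b|\,|\theta|\,|X|\quad\text{almost everywhere.}
\]

For each cyclic permutation $(j,k,l)$ of $(1,2,3)$, take $b=e_j$ and $\theta$ proportional to $e_k+ie_l$, where $e_1,e_2,e_3$ is the standard basis. Taking real parts gives $|\dr_kX_j|\le C|X|$. With $\omega=(1,1,1)$, an integration by parts shows that
\[
\tau\|e^{\tau\omega\cdot x}X_j\|_{L^2}\le\|e^{\tau\omega\cdot x}\dr_kX_j\|_{L^2}\le C\|e^{\tau\omega\cdot x}X\|_{L^2}.
\]
Summing over $j$ and taking $\tau$ large, we obtain $X=0$. So $d=0$, that is, $\mu_1=\mu_2$. Since $1-\nu=\mu/(\lambda+2\mu)$, we also have $\lambda_1=\lambda_2$. \cqfd

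\section{Concluding remarks}

We have shown that boundary measurements determine an arbitrary bounded measurable $\lambda$ together with a $C^{1,1}$ shear modulus. The result concerns uniqueness only: the proof gives neither a stability estimate nor an algorithm. It also leaves open the case of a discontinuous shear modulus, since the change of function removes the singularities of $\lambda$ but involves two derivatives of $\mu$.

\appendix

\section{A multiplier lemma}\label{appA}

This is a standard product estimate, and we include a proof for completeness.

\begin{lem}\label{mult}
Let $|s|<1$ and let $m$ be a bounded $C^1$ function on $\R^2$ with $\g m\in L^2$. Then
\[
\|mg\|_{H^s}\le C_s\big(\|m\|_{L^\infty}+\|\g m\|_{L^2}\big)\|g\|_{H^s}.
\]
\end{lem}

\Proof By duality we may assume $0<s<1$. We normalize the bracket to be $1$. Let $H$ be the maximal function of $|\g m|$, so that $\|H\|_{L^2}\le C$. The planar Poincar\'e--Sobolev inequality, summed over dyadic discs, gives
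\[
r^{-2}\int_{|y|<r}|m(z+y)-m(z)|^2dy\le C\min\big(1,r^2H(z)^2\big).
\]
Hence $\int|m(z+y)-m(z)|^2|y|^{-2-2s}dy\le CH(z)^{2s}$. The squared Gagliardo seminorm of $mg$ is therefore at most $C\|g\|_{H^s}^2+C\int H^{2s}|g|^2$. We conclude by H\"older's inequality and the embedding $H^s\subset L^{2/(1-s)}$. \cqfd

\section{Transport operators in partial Sobolev spaces}\label{appB}

For $U\subset\R^3$, let $\mathcal X^s(U)=L^2(U;H^s(\C))$, the Sobolev regularity being in $z$ only. Bounded measurable functions of $x$, and test functions of $z$, are bounded multipliers on these spaces. The next lemma adapts H\"ormander's construction of fundamental solutions \cite[Section 7.3]{Ho}.

\begin{lem}\label{fund}
Let $U$ be a ball of radius $\rho$, let $k\in\R^3$, and put $D_{z,k}=D_z+\theta(z)\cdot k$. There is a linear operator $K$, acting separately for each $z$, with the following properties for all $|s|<1$.
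\begin{itemize}
\item[(i)] $\|Kf\|_{\mathcal X^s(U)}\le C_s\rho\|f\|_{\mathcal X^s(U)}$, where $C_s$ is independent of $U$ and $k$.
\item[(ii)] $D_{z,k}Kf=f$ in $U$ for $f\in\mathcal X^0(U)$.
\item[(iii)] $KD_{z,k}u=u$ if $u,D_{z,k}u\in\mathcal X^s(U)$ and $u$ has compact support in $U\times\C$.
\end{itemize}
\end{lem}

\Proof By scaling and translation, let $U$ be the unit ball. Functions on $U$ are extended by zero. The symbol of $D_{z,k}$ is $Q_\xi(z)=\theta(z)\cdot(i\xi+k)$. For a function $m$ on $\C$, let $m(Q)$ be the Fourier multiplier in $x$ with symbol $m(Q_\xi(z))$.

For each $\xi$, $Q_\xi$ is a polynomial of degree at most two in $z$. The change of variables formula gives
\[
\|\g_z(m\circ Q_\xi)\|_{L^2}^2\le2\|\g m\|_{L^2}^2,
\]
whatever $\xi$ and $k$ are. By Lemma \ref{mult} and Plancherel's theorem in $x$, the operator $m(Q)$ is bounded on $\mathcal X^s(\R^3)$, with norm at most $C_s(\|m\|_{L^\infty}+\|\g m\|_{L^2})$.

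Choose $\chi\in C_c^\infty(\{|\zeta|<2\})$ equal to $1$ for $|\zeta|\le1$. Set $m_0(\zeta)=(1-\chi(\zeta))/\zeta$, and $m_t(\zeta)=\chi(\zeta)/(\zeta+t)$ for $|t|=3$. These functions are uniformly bounded, and their gradients are uniformly bounded in $L^2$. The vector $n_0=(1,-i,0)$ satisfies $\theta(z)\cdot n_0=1$ for all $z$. Define
\[
Kf=m_0(Q)f+\frac1{6\pi}\int_{|t|=3}e^{tn_0\cdot x}\,m_t(Q)\big[e^{-tn_0\cdot x}f\big]\,|dt| .
\]
The exponentials are bounded on $U$ and do not depend on $z$, which proves (i).

Since $D_{z,k}e^{tn_0\cdot x}=e^{tn_0\cdot x}(D_{z,k}+t)$, we have
\[
D_{z,k}Kf=(1-\chi)(Q)f+\frac1{6\pi}\int_{|t|=3}e^{tn_0\cdot x}\chi(Q)\big[e^{-tn_0\cdot x}f\big]\,|dt| .
\]
The integrand is entire in $t$, so its mean is $\chi(Q)f$. This proves (ii). The same computation proves (iii) for test functions. The general case follows by mollifying first in $x$ and then in $z$. \cqfd

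\noindent{\bf Proof of Proposition \ref{holo}.} By Lemma \ref{transp}(i), $\Gamma(\cdot,z)$ is unique and locally bounded in $L^2$. Weak limits of solutions are solutions, so $\Gamma$ is weakly continuous in $z$. It thus suffices to prove that $\dr_{\bar z}\Gamma=0$ as a distribution.

Fix $\eta\in C_c^\infty(\C)$. Let $\tilde M$ be $M$ multiplied by a test function of $z$ equal to $1$ near the support of $\eta$. Then $\tilde M$ is a bounded multiplier on every $\mathcal X^s$.

\emph{A small gain of regularity.} Take $K$ for the ball $2B$ and $k=0$. For $u\in\mathcal X^0(B)$, extended by zero, let $Tu=u-K(\tilde Mu)\in\mathcal X^0(2B)$. We claim that
\begin{equation}\label{below}
\|u\|_{\mathcal X^0}\le C\|Tu\|_{\mathcal X^0}.
\end{equation}
Let $v=K(\tilde Mu)=u-Tu$, and take $\psi\in C_c^\infty(2B)$ equal to $1$ near $\overline B$. We have $D_zv=\tilde Mu$, and $v=-Tu$ on the support of $\g\psi$. Therefore
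\[
(D_z-\tilde M)(\psi v)=\psi\tilde M\,Tu-(D_z\psi)\,Tu .
\]
Divide by $|\theta(z)|$ and apply Lemma \ref{transp}(i). This gives $\|\psi v\|_{L^2}\le C\|Tu\|_{L^2}$ uniformly in $z$, and \eqref{below} follows.

By \eqref{below}, for small $c>0$ the operator $I-cT^*T$ has norm less than $1$ on $\mathcal X^0(B)$. Since $T$ is bounded on $\mathcal X^{1/2}$ and on $\mathcal X^{-1/2}$, the operators $T^*$ and $I-cT^*T$ are bounded on $\mathcal X^{1/2}$. By interpolation, $I-cT^*T$ has norm less than $1$ on $\mathcal X^s(B)$ for some $s\in(0,\frac12)$. Its Neumann series converges in both spaces, so $(T^*T)^{-1}$ preserves $\mathcal X^s(B)$.

For $u=\eta\Gamma$, Lemma \ref{fund}(iii) gives $Tu=K(\eta F)$, which belongs to $\mathcal X^{1/2}$. Hence $\eta\Gamma=(T^*T)^{-1}T^*K(\eta F)\in\mathcal X^s(B)$.

\emph{Uniqueness in a negative space.} Let $W=\eta\,\dr_{\bar z}\Gamma=\dr_{\bar z}(\eta\Gamma)-(\dr_{\bar z}\eta)\Gamma$. Then $W\in\mathcal X^{s-1}$, and $s-1>-1$. Since $\theta$, $M$ and $F$ are polynomials in $z$,
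\[
D_zW=\tilde MW .
\]
Suppose that $W\neq0$, and place the origin outside $\overline\Om$. Let $x_0$ be a point of the $x$-support of $W$ with $R=|x_0|$ maximal, and let $\omega=x_0/R$. Choose $\rho$ so small that $C_{s-1}\rho$ times the multiplier norm of $\tilde M$ on $\mathcal X^{s-1}$ is at most $\frac12$.

For small $\delta>0$, the part of the support where $\omega\cdot x\ge R-2\delta$ lies in a compact subset of the ball of center $x_0$ and radius $\rho$. Let $\psi$ be a smooth function of $\omega\cdot x$, equal to $0$ below $R-2\delta$ and to $1$ above $R-\delta$. Then $u=e^{\tau\omega\cdot x}\psi W$ satisfies
\[
D_{z,-\tau\omega}\,u=\tilde Mu+e^{\tau\omega\cdot x}(D_z\psi)W .
\]
Parts (i) and (iii) of Lemma \ref{fund} give
\[
\|e^{\tau\omega\cdot x}\psi W\|_{\mathcal X^{s-1}}\le Ce^{\tau(R-\delta)}\|W\|_{\mathcal X^{s-1}},
\]
with $C$ independent of $\tau>0$. Letting $\tau\to\infty$, we find that $W=0$ where $\omega\cdot x>R-\delta$. This contradicts the choice of $x_0$. So $W=0$, and $\eta$ was arbitrary. \cqfd

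\begin{thebibliography}{99}

\bibitem{Al} G. Alessandrini. Singular solutions of elliptic equations and the determination of conductivity by boundary measurements. {\em J. Differential Equations}, 84 (1990), 252--272.

\bibitem{ANS} H. Ammari, L.H. Nguyen, and L. Seppecher. Reconstruction and stability in acousto-optic imaging for absorption maps with bounded variation. arXiv:1405.2679.

\bibitem{BFMRV} E. Beretta, E. Francini, A. Morassi, E. Rosset, and S. Vessella. Lipschitz continuous dependence of piecewise constant Lam\'e coefficients from boundary data: the case of non-flat interfaces. {\em Inverse Problems}, 30 (2014), 125005.

\bibitem{Ce} M. Ceki\'c. Calder\'on problem for systems via complex parallel transport. Preprint, 2023.

\bibitem{Es} G. Eskin. Global uniqueness in the inverse scattering problem for the Schr\"odinger operator with external Yang--Mills potentials. {\em Comm. Math. Phys.}, 222 (2001), 503--531.

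\bibitem{ER} G. Eskin and J. Ralston. On the inverse boundary value problem for linear isotropic elasticity. {\em Inverse Problems}, 18 (2002), 907--921.

\bibitem{Fo} O. Forster. {\em Lectures on Riemann Surfaces}. Springer, 1981.

\bibitem{Ho} L. H\"ormander. {\em The Analysis of Linear Partial Differential Operators I}. Springer, 1983.

\bibitem{Ik} M. Ikehata. Inversion formulas for the linearized problem for an inverse boundary value problem in elastic prospection. {\em SIAM J. Appl. Math.}, 50 (1990), 1635--1644.

\bibitem{IY} O.Yu. Imanuvilov and M. Yamamoto. Global uniqueness in inverse boundary value problems for the Navier--Stokes equations and Lam\'e system in two dimensions. {\em Inverse Problems}, 31 (2015), 035004.

\bibitem{KU} K. Krupchyk and G. Uhlmann. Uniqueness in an inverse boundary problem for a magnetic Schr\"odinger operator with a bounded magnetic potential. {\em Comm. Math. Phys.}, 327 (2014), 993--1009.

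\bibitem{LNUW} C.-L. Lin, G. Nakamura, G. Uhlmann, and J.-N. Wang. Quantitative strong unique continuation for the Lam\'e system with less regular coefficients. {\em Methods Appl. Anal.}, 18 (2011), 85--92.

\bibitem{NU} G. Nakamura and G. Uhlmann. Global uniqueness for an inverse boundary problem arising in elasticity. {\em Invent. Math.}, 118 (1994), 457--474. Erratum, 152 (2003), 205--207.

\bibitem{OA1} OpenAI. Nonuniqueness for bounded measurable scalar conductivities in three dimensions. Preprint, github.com/openai/math, 2026.

\bibitem{OA2} OpenAI. Global uniqueness in smooth isotropic elasticity. Preprint, 2026 (cited from memory).

\end{thebibliography}
\end{document}
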